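\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\DeclareMathOperator{\tr}{tr}
\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\EE}{\mathbb E}

\begin{document}

\title{Debye's Law for Quantum Crystals with Non-convex Interactions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Debye $T^3$ law for a quantum crystal without making the harmonic approximation. The potential energy may be non-convex, and in particular it may be invariant under rotations. The atoms are assumed to be heavy, but their masses, the interaction and Planck's constant are all fixed as the temperature goes to zero. The coefficient in the law is given by Debye's formula, evaluated with the elastic constants of the interacting ground state. The method is a renormalization group analysis of the path integral.
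\end{abstract}

\maketitle

\section{Introduction}

The specific heat of a cold insulating crystal is proportional to $T^3$, with a coefficient that can be computed from the speeds of sound. Debye \cite{Debye} found this law in 1912 by treating the solid as an elastic continuum. Shubin and Sunada \cite{SS} derived it rigorously for harmonic vibrations of a crystal lattice. With Boltzmann's constant set equal to one, the specific heat per unit cell satisfies
\begin{equation}\label{debye}
C(T)\sim\frac45\pi^4c_0\hslash^{-3}T^3,\qquad
c_0=\frac{\mathbf V}{3}\int_{S^2}\tr A_\Omega^{-3/2}\,d\Omega .
\end{equation}
Here $\mathbf V$ is the volume of the cell, and $A_\chi$ is the {\it acoustic matrix}, whose eigenvalues are the squared frequencies of elastic waves with wave vector $2\pi\chi$.

Both derivations keep only the quadratic part of the potential energy. Cooling does not justify this step, because the zero-point motion survives at $T=0$. The anharmonic terms change the energy per cell by a fixed amount, whereas the thermal energy to be computed is of order $T^4$. So one has to explain why the law holds when the phonons interact, and what $c_0$ should then be.

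Physicists answered this in the 1960s by formal many-body arguments (Barron and Klein \cite{BK}, G\"otze \cite{Gotze}). Let $U_0(F)$ be the exact ground state energy per cell under a homogeneous strain $F$, and let $m(V_0)$ be the mass of a cell. Their prediction is that \eqref{debye} remains true with
\begin{equation}\label{acoustic}
\mathbf b\cdot A_\chi\mathbf b=\frac{4\pi^2}{m(V_0)}\,
\frac{d^2}{dt^2}\Big|_{t=0}U_0(F+t\,\mathbf b\otimes\chi)\qquad(\mathbf b\in\R^3).
\end{equation}

Our purpose is to prove this prediction. We take any crystal lattice in $\R^3$ and an analytic interaction of finite range for which the lattice is globally stable, in the sense of Section \ref{s:lattice}. We assume that $\hslash$ is below a threshold which depends on the crystal but not on $T$. Equivalently, the atoms are heavy. We show that the free energy $f(T,F)$ per cell, in the thermodynamic limit, is smooth at low temperature and small strain, and that for some $\eta>0$
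\begin{equation}\label{intro}
f(T,F)=U_0(F)-\frac{\pi^4}{15}c_0(F)\hslash^{-3}T^4+O(T^{4+\eta}).
\end{equation}
The expansion may be differentiated any number of times in $T$ and $F$ (Theorem \ref{main}). Two derivatives in $T$ give \eqref{debye}. One derivative in $F$ gives the $T^4$ law for the thermal stress, an effect which the harmonic theory does not contain.

It matters that the potential is not assumed convex. The energy of a real solid is unchanged by rotations, so its set of minima is not convex. This excludes the methods based on convexity, such as those of \cite{FS,NS} for classical gradient fields. We know of no earlier proof of \eqref{debye} for a rotation invariant interaction. The rigorous theory of quantum anharmonic crystals in \cite{AKKR} concerns atoms pinned by an external potential, which have no acoustic branches. The analogue of the leading term in \eqref{intro} for the Heisenberg ferromagnet was proved in \cite{CGS}. There the ground state is explicit and the dispersion law is not renormalized.

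The closest mathematical work is that of Adams, Buchholz, Koteck\'y and M\"uller \cite{ABKM}. They proved strict convexity of the free energy and a Gaussian scaling limit for {\it classical} lattices with non-convex interactions, using the renormalization group of \cite{GK,BY,Brydges}. (See \cite{BCS} for recent work on non-convex classical models.) We take from these works the expansion in polymers and the tuning of a Gaussian reference measure. From \cite{ABKM} in particular we take the use of a null Lagrangian, the idea of weights that follow the Gaussian integration, and the device of assigning a small polymer to a single block. Our decomposition of the covariance by polynomials is in the spirit of \cite{Bau}.

The quantum problem requires more. Its path integral has a continuous time direction of length $\hslash/T$, so it looks four-dimensional at short distances and three-dimensional at long ones. The Debye term is a finite-size correction, of order one in each space-time cube of side $\hslash/T$. We construct a flow that passes through the change of dimension with uniform bounds. We use it twice. Tuned at temperature zero and stopped at the scale $\hslash/T$, it gives \eqref{intro}. Tuned at temperature $T$ and continued through all scales, it gives the smoothness needed to differentiate \eqref{intro}. Nothing is extracted from the polymer activities along the way, and this keeps the proof short enough to be given in full.

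\section{Crystal lattices and their potential energy}\label{s:lattice}

As in \cite{SS}, a crystal lattice is a connected, locally finite graph $X=(V,E)$ with a realization $\varPhi:V\to\R^3$, periodic under a lattice $\Lambda\subset\R^3$, such that $V_0=V/\Lambda$ is finite. The masses $m(x)>0$ are periodic. An oriented edge $e$ has origin $oe$, terminus $te$ and bond vector $v(e)=\varPhi(te)-\varPhi(oe)$.

Fix a finite set $\mathcal E\subset E$ whose translates contain every edge in at least one orientation, and put $\R^M=(\R^3)^{\mathcal E}$. For a displacement $u:V\to\R^3$ and a real $3\times3$ matrix $F$, define elements of $\R^M$ by
$$
du(\sigma)=\big(u(\sigma te)-u(\sigma oe)\big)_{e\in\mathcal E}\quad(\sigma\in\Lambda),\qquad
\xi_F=\big(Fv(e)\big)_{e\in\mathcal E}.
$$
The potential energy under the strain $F$ is $\sum_\sigma W(du(\sigma)+\xi_F)$, where $W:\R^M\to\R$ and $W(0)=0$. Many-body forces are thus allowed. We assume, for some $\nu\ge2$:

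\smallskip
(W1) $W$ extends holomorphically to a strip $|{\rm Im}\,\xi|<r_0$, on which $|W(\xi)|\le C(1+|\xi|)^\nu$.
\smallskip

\noindent We also assume {\it one} of the following stability conditions.

\smallskip
(W2) $W(\xi)\ge c(|\xi|^2+|\xi|^\nu)$ on $\R^M$.

\smallskip
(W2$'$) $\nu\ge3$ and $W(\xi)\ge c\big(r(\xi)^2+r(\xi)^\nu\big)$ on $\R^M$, where
$$
r(\xi)=\min_{O\in SO(3)}|\xi-\xi_{O-I}|.
$$
Moreover, for some $x_0\in V$ the edges of $\mathcal E$ connect the eight vertices $\sigma x_0$, where $\sigma$ runs over the corners of a fundamental parallelotope of $\Lambda$ at the origin.

\medskip
\noindent{\bf Examples.} (1) The harmonic energy $\frac12\sum_eA(e)\xi_e\cdot\xi_e$ of \cite{SS} satisfies (W1) and (W2). So does any polynomial with positive definite leading part whose only global minimum is a non-degenerate one at $0$, with value $0$. It may have any number of other local minima.

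(2) Suppose that $W$ is invariant under simultaneous rotation of the deformed bonds $b_e=v(e)+\xi_e$. The inequality in (W2$'$) then says that $W$ is minimal exactly at the rigid rotations, is non-degenerate transversally to them, and grows with order $\nu$. Such a $W$ is never convex. For a concrete case with $\nu=8$, let $\mathcal E$ be as in (W2$'$), choose three linearly independent bonds, put $g_{ee'}=b_e\cdot b_{e'}-v(e)\cdot v(e')$, and take
$$
W=\sum_{e,e'\in\mathcal E}(g_{ee'}^2+g_{ee'}^4)
+\big(\det(b_{e_1},b_{e_2},b_{e_3})-\det(v(e_1),v(e_2),v(e_3))\big)^2.
$$

The next lemma, whose idea is from \cite{ABKM}, reduces (W2$'$) to (W2).

\begin{lemma}\label{null}
Under {\rm (W2$'$)} there is a cubic polynomial $W_*$ such that $W+tW_*$ satisfies {\rm (W2)} for small $t>0$, and such that for every $N\Lambda$-periodic $u$
$$
\sum_{\sigma\in\Lambda/N\Lambda}W_*(du(\sigma)+\xi_F)=N^3\big(\det(I+F)-1-\tr F\big).
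$$
\end{lemma}

\begin{proof}
Choose paths in $\mathcal E$ from $x_0$ to the eight vertices. Summing $\xi$ along them gives a vector at each corner of the parallelotope. Let $\tilde u$ be the trilinear interpolation of these vectors, and let $W_*(\xi)$ be the mean of $\det(I+\nabla\tilde u)-1-{\rm div}\,\tilde u$. For $\xi=du(\sigma)+\xi_F$ the interpolations fit together, after adding constants, into a Lipschitz map of the form $Fx+\text{periodic}$. The identity follows because the determinant is a null Lagrangian.

The polynomial $W_*$ has no constant or linear term, and $W_*(\xi_{O-I})=\tr(I-O)=\frac12|O-I|^2$. If $O$ realizes $r=r(\xi)$, Taylor's formula gives
$$
W_*(\xi)\ge\tfrac12|O-I|^2-C(|O-I|r+r^2+r^3)\ge\tfrac14|O-I|^2-C(r^2+r^\nu).
$$
Since $|\xi|\le r+C|O-I|$, this proves (W2) for small $t$.
\end{proof}

\section{The quantized lattice}\label{s:quant}

Consider $N\Lambda$-periodic displacements with $\sum_xm(x)u(x)=0$. On the square integrable functions of these displacements, the Hamiltonian is
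$$
\widehat H_{N,F}=-\sum_{x\in V/N\Lambda}\frac{\hslash^2}{2m(x)}\Delta_{u(x)}
+\sum_{\sigma\in\Lambda/N\Lambda}W(du(\sigma)+\xi_F).
$$
With $N\to\infty$ through powers of two, we define
\begin{equation}\label{limits}
f(T,F)=-\lim\frac{T}{N^3}\log\tr e^{-\widehat H_{N,F}/T},\qquad
U_0(F)=\lim\frac{\inf{\rm spec}\,\widehat H_{N,F}}{N^3}.
\end{equation}
The existence of these limits will be part of the result. The internal energy is $U=f-T\partial_Tf$, and the specific heat is $\partial_TU$.

Adding $tW_*$ to $W$ changes $f$ and $U_0$ by the same polynomial in $F$, which is affine on the lines $F+s\,\mathbf b\otimes\chi$. It affects neither \eqref{acoustic} nor \eqref{intro}. So we assume (W2) from now on. We use the Hessian $W''(0)$ as the scalar product on $\R^M$, and denote by $c_1<1$ the resulting constant in (W2). We identify $\Lambda$ with $\Z^3$.

Write $\hslash/T=\tau\beta$, where $\beta$ is a power of two and $\tau$ is close to a number $\tau_0\in[1,2]$. Put
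$$
g=\hslash/\tau,\quad W_g(\xi)=g^{-1}W(\sqrt g\,\xi),\quad J=\tau\,d\,m^{-1/2},\quad y=g^{-1/2}\xi_F.
$$
Replacing $u$ by $(\hslash\tau/m)^{1/2}u$ turns $\widehat H_{N,F}/g$ into
$$
-\tfrac12\Delta+\sum_\sigma W_g(Ju(\sigma)+y).
$$
Let $\phi_{\beta,N}(\tau,y)$ be the free energy per cell of this operator at inverse temperature $\beta$. Then $f=g\lim_N\phi_{\beta,N}$. We treat $y\in\R^M$ as a free parameter.

We shall compare this system with a harmonic crystal that is to be chosen later. For a symmetric matrix $q$ with $|q|\le\frac12$, let $\phi^0_{\beta,N}(q,\tau)$ be the free energy per cell for the potential $\frac12u\cdot au$, where $a=J^*(1+q)J$. Let $J(k)$ and $a(k)$, for $k\in[-\pi,\pi]^3$, be the Bloch components. As $X$ is connected, $a(k)\ge c|k|^2$, and the kernels of $a(0)$ and $J(0)$ both consist of the three translations. We have
\begin{equation}\label{harm}
\phi^0_\beta:=\lim_N\phi^0_{\beta,N}=\int\tr\Big(\tfrac12\sqrt{a(k)}+\beta^{-1}\log\big(1-e^{-\beta\sqrt{a(k)}}\big)\Big)\frac{dk}{(2\pi)^3}.
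\end{equation}

In the path integral of the harmonic crystal, $\zeta=Ju$ is a centered Gaussian field on the {\it lattice lines} $(\R/\beta\Z)\times(\Z/N\Z)^3$. Its covariance has the symbol
$$
G(p)=J(k)\big(\omega^2+a(k)\big)^{-1}J(k)^*,\qquad p=(\omega,k),
$$
and $0\le G\le(1+q)^{-1}$. At $p=0$ the inverse is taken on the complement of the kernel. We write $\EE_G$ for the expectation, and $\int$ for integration in time combined with summation over sites.

Let $\nabla^\alpha$ denote forward differences with unit steps in the four directions. Let $\mathcal H$ be the finite-dimensional space of coefficients $H=(\lambda,\mu,q)$ of the expressions
$$
H(\xi)=\lambda+\sum_{|\alpha|\le2}\mu_\alpha\cdot\nabla^\alpha\xi+\tfrac12\xi\cdot q\xi .
$$
Let $P$ be the orthogonal projection of $\R^M$ onto the range of $J(0)$, and put
\begin{equation}\label{calU}
\mathcal U(\xi)=W_g(\xi+y-P\mu_0)-\tfrac12\xi\cdot\xi+P\mu_0\cdot\xi-H(\xi).
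\end{equation}
Adding a vector in the range of $P$ to $y$ does not change $\phi_{\beta,N}$, since it amounts to a translation of $u$. The mean of $Ju$ lies in the range of $P$, and differences integrate to zero. Therefore, for any $H$ and any constant $\bar\xi$ with $P(1+q)\bar\xi=0$, the Feynman--Kac formula gives
\begin{multline}\label{FK}
\phi_{\beta,N}(\tau,y+\bar\xi)=\phi^0_{\beta,N}(q,\tau)+\lambda+(1-P)\mu_0\cdot\bar\xi+\tfrac12\bar\xi\cdot(1+q)\bar\xi\\
-\frac1{\beta N^3}\log\EE_G\exp\Big(-\int\mathcal U(\bar\xi+\zeta)\Big).
\end{multline}
Our task is to choose $H$ so that the last term is negligible.

We shall fix first a large power of two $L$, then a small $\epsilon>0$, and require $\hslash\le\epsilon^4$. Until Section \ref{s:free}, the constants $c,C$ are independent of $L,\epsilon,\hslash,\beta,N$ and of the scale $j$. A constant $C_L$ may also depend on $L$, and on the order of any derivative being estimated.

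\section{Decomposition of the phonon covariance}

Write $z=(q,\tau)$, with $|q|\le\frac12$ and $\frac12\le\tau\le3$. A symbol has {\it range} $\ell$ if its kernel vanishes at distances greater than $\ell$. All distances are taken in the maximum norm. When $\beta$ or $N$ is finite, symbols are restricted to the dual momenta. This periodizes the kernels and preserves ranges and inequalities.

\begin{lemma}\label{frd}
There is a power of two $\ell_0\ge16$, independent of $L$, and a decomposition $G=\sum_{j\ge0}G_j$ with the following properties, where $\ell_j=\ell_0L^j$.

$1)$ $G_j\ge0$, and $G_j$ has range $\ell_j/4$.

$2)$ $G_{>j}:=\sum_{i>j}G_i\le C(1+\ell_j|p|)^{-20}$.

$3)$ $G_j$ and each of its derivatives in $z$ have norm at most $C_L\gamma_j(p)$, where $\gamma_0=(1+\omega^2)^{-1}$ and
$$
\gamma_j=\min\big(1,\ell_j^2|p|^2+\ell_j^{-1}\big)(1+\ell_j|p|)^{-20}\qquad(j\ge1).
$$

$4)$ There are scalar symbols $\rho_j\ge c\gamma_j$ of range $\ell_j/4$ with $\sum_j\rho_j\le C$.
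\end{lemma}

\begin{proof}
Let $\psi(\omega)$ be the convolution of $(\omega^2+b^2)^{-1}$ with an even probability density whose Fourier transform lies in $C_c^\infty$. Then $\psi$ has finite range. By Taylor's formula, $1/\psi=\omega^2+b^2+O(1)$ uniformly for large $b$. Fix $b$ so that $1/\psi\ge\omega^2+\|a\|$ for all $z$. The symbol $S=\psi(\omega)(\omega^2+a(k))$ has finite range and satisfies
$$
c\min(1,|p|^2)\le S\le1 .
$$
Also $1-S$ and all its derivatives in $z$ are $O((1+\omega^2)^{-1})$.

Define polynomials $\Pi_i$, of degree less than $2L^i$, by
$$
\Pi_i(\sin^2\vartheta)=\Big(\frac{\sin 2L^i\vartheta}{2L^i\sin\vartheta}\Big)^2 .
$$
Then $\Pi_i(0)=1$, $\Pi_0(x)=1-x$, and $0\le\Pi_i\le\min(1,L^{-2i}x^{-1})$ on $[0,1]$. Put $\Psi_j=\prod_{i=0}^j\Pi_i^{10}$, $\Psi_{-1}=1$, and
$$
G_j=J\,\psi\,S^{-1}\big(\Psi_{j-1}(S)-\Psi_j(S)\big)J^*.
$$
Since $(\Psi_{j-1}-\Psi_j)/x$ is a polynomial of degree $O(L^j)$ which is nonnegative on $[0,1]$, we obtain 1) for large $\ell_0$. We have $G_{>j}=J(\omega^2+a)^{-1}\Psi_j(S)J^*$, and the factors $\Pi_0^{10}$ and $\Pi_j^{10}$ give 2).

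For $j=0$, 3) is clear. For $j\ge1$ write $(\Psi_{j-1}-\Psi_j)/x=(1-x)^{10}\Theta_j(x)$, where
$$
\Theta_j=x^{-1}(1-\Pi_j^{10})\prod_{1\le i<j}\Pi_i^{10}.
$$
For all $r$ and $n$ we have, on $[0,1]$,
\begin{equation}\label{theta}
|\Theta_j^{(r)}(x)|\le C_{L,r,n}\,\ell_j^{2r+2}(1+\ell_j^2x)^{-n}.
\end{equation}
Indeed, by Markov's inequality a derivative of the $i$-th factor costs $CL^{2i}$, and $x^{-1}(1-\Pi_j^{10})$ is at most $CL^{2j}$. In each term of Leibniz's rule, at least $n$ of the last $r+n$ factors $\Pi_i^{10}$ are not differentiated, and these supply the decay. (For $j\le r+n$ there is nothing to prove.)

The $r$-th derivative of a function of a Hermitian matrix is given by divided differences. So it is bounded by a constant times the maximum of the $r$-th derivative of the function on an interval containing the spectrum. For $|p|\ge c$, \eqref{theta} therefore bounds every $z$-derivative of $G_j$ by $C_{L,n}\ell_j^{-n}(1+\omega^2)^{-10}$, for any $n$.

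For small $p$, a unitary matrix depending smoothly on $(k,z)$ splits $S$ into an acoustic block $S_1$ of size three and an optical block $S_2\ge c$. It splits $J$ as $(J_1,J_2)$. The optical block is estimated as before. Since $J_1=0$ at $k=0$ for every $z$, we have $J_1=O(|p|)$ and $S_1=O(|p|^2)$, together with all $z$-derivatives, while $S_1\ge c|p|^2$. By \eqref{theta} the acoustic block contributes at most $C_{L,n}\ell_j^2|p|^2(1+\ell_j|p|)^{-n}$. This proves 3).

Finally, multiply the kernel of $(1+\ell_j^2|p|^2)^{-1}$ by $h(\cdot/\ell_j)$, where $h\ne0$ is smooth, positive definite and supported within distance $1/16$ of $0$. The resulting symbol $h_j$ is a convolution with a nonnegative, rapidly decreasing function of width $\ell_j^{-1}$. Hence it is comparable to $(1+\ell_j|p|)^{-2}$. Then 4) holds with
$$
\rho_j=\ell_j^2\Big(\omega^2+\sum_{i=1}^3(2-2\cos k_i)\Big)h_j^2+\ell_j^{-1}.\qedhere
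$$
\end{proof}

We write $\EE_j$ and $\EE_{>j}$ for the expectations with covariances $G_j$ and $G_{>j}$.

\section{Polymers and weights}

We work in $(\R/\beta\Z)\times(\R/N\Z)^3$, where $\beta\ge4\ell_0$ and $N$ are powers of two or infinite. We consider only scales $j$ with $4\ell_j\le N$. A {\it $j$-block} is the image of a half-open cube of the grid of mesh $\ell_j$. If $\beta\le\ell_j$, it covers the whole time circle. Its volume is
$$
n_j=\min(\ell_j,\beta)\,\ell_j^3 ,
$$
and the ratio $\kappa=n_{j+1}/n_j$ satisfies $L^3\le\kappa\le L^4$.

A {\it $j$-polymer} $Y$ is a union of finitely many $j$-blocks, and $|Y|$ is their number. Blocks touch if their closures meet, and connectedness refers to this relation. Let $Y^+$ be the $\ell_j/4$-neighborhood of $Y$. If $Y_1$ and $Y_2$ do not touch, then $Y_1^+$ and $Y_2^+$ are at distance at least $\ell_j/2$.

Fields will be $C^3$ functions of all four variables, although our functionals depend only on their values on the lattice lines. The symbols $\int_B$ and $L^2(Y^+)$ refer to these lines. For a $j$-block $B$ put
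$$
|\xi|_{j,B}=n_j^{1/2}\max_{0\le|\alpha|\le3}\ell_j^{|\alpha|}\sup_{B^+}|\partial^\alpha\xi|,
$$
and define $[\xi]_{j,B}$ in the same way with $1\le|\alpha|\le3$. Then
\begin{equation}\label{poinc}
|\xi|_{j,B}^2\le C\Big(\int_B|\xi|^2+[\xi]_{j,B}^2\Big).
\end{equation}
If $B'$ is a $(j+1)$-block and $B^+\subset B'^+$, then
\begin{equation}\label{scale}
|\xi|_{j,B}\le\kappa^{-1/2}|\xi|_{j+1,B'},\qquad[\xi]_{j,B}\le\kappa^{-1/2}L^{-1}[\xi]_{j+1,B'}.
\end{equation}

Let $\zeta$ be a Gaussian field whose symbol is at most $C(1+\ell_j|p|)^{-20}$. Extend it between the lattice lines by its Fourier representation, sharing equally the modes on the boundary of the Brillouin zone. By Sobolev's inequality, $\sum_{B\subset Y}|\zeta|_{j,B}^2$ is at most $C$ times the sum over $|\alpha|\le6$ of the Lebesgue integrals of $|\ell_j^{|\alpha|}\partial^\alpha\zeta|^2$ over $Y^+$. (If $\beta\le\ell_j$, apply the inequality on the universal cover.) As a quadratic form in independent standard Gaussians, this sum has norm at most $C$ and trace at most $C|Y|$. Hence, for some $t_0>0$,
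\begin{equation}\label{moment}
\EE\exp\Big(t_0\sum_{B\subset Y}|\zeta|_{j,B}^2\Big)\le C^{|Y|},\qquad
\EE\max_{B\subset Y}|\zeta|^2_{j,B}\le C|Y|.
\end{equation}

Choose $1<\theta_1<\theta_2<\theta_3=(1-c_1)^{-1}$. Put $z_0=(0,\tau_0)$ and
$$
\Gamma_j=\theta_2-\theta_1\sum_{i\le j}\big(G_i(z_0)+\delta\rho_i\big).
$$
This symbol has range $\ell_j/4$. Since $G(z_0)\le1$, we can fix $\delta>0$ so that $c\le\Gamma_j\le\theta_2$ for all $j$. From now on $z$ is restricted to a ball about $z_0$, of radius depending on $L$, in which $G_i(z)\le G_i(z_0)+\delta\rho_i$ for all $i$. Such a ball exists by Lemma \ref{frd}. In it,
\begin{equation}\label{gamma}
\Gamma_j-\theta_1G_{j+1}\ge\Gamma_{j+1},\qquad\Gamma_j-\theta_1G_{>j}\ge c .
\end{equation}

For a symbol $\Gamma\ge c$ put
$$
\|\xi\|^2_{\Gamma,Y}=\sup_{h\in L^2(Y^+)}\big(2(h,\xi)-(h,\Gamma h)\big).
$$
This is the quadratic form of the inverse of the compression of $\Gamma$ to $L^2(Y^+)$. It increases with $Y^+$ and decreases with $\Gamma$. With $t_1=t_0(\theta_1-1)/2\theta_1$, the {\it weight} of $Y$ is
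$$
w_j^Y(\xi)=\exp\Big(\tfrac12\|\xi\|^2_{\Gamma_j,Y}+t_1\sum_{B\subset Y}[\xi]_{j,B}^2\Big).
$$

\begin{lemma}\label{weights}
$1)$ If $Y_1$ and $Y_2$ do not touch, then $w_j^{Y_1\cup Y_2}=w_j^{Y_1}w_j^{Y_2}$.

$2)$ $\log w_j^B(\xi)\ge c|\xi|^2_{j,B}$ and $\log w_j^Y(\xi)\le C\sum_{B\subset Y}|\xi|^2_{j,B}$.

$3)$ For $\EE=\EE_{j+1}$ or $\EE_{>j}$,
$$
\EE\,w_j^Y(\xi+\zeta)\le C^{|Y|}\exp\Big(C\sum_{B\subset Y}|\xi|^2_{j,B}\Big).
$$

$4)$ Suppose that each block $B$ of $Y$ satisfies $B^+\subset B'^+$ for some block $B'$ of a $(j+1)$-polymer $Y'$. Then $\EE_{j+1}w_j^Y(\xi+\zeta)\le C^{|Y|}w_{j+1}^{Y'}(\xi)$.
\end{lemma}

\begin{proof}
Part 1) follows from the range of $\Gamma_j$, and 2) from \eqref{poinc} and $c\le\Gamma_j\le\theta_2$.

Let $\tilde G$ be $G_{j+1}$ or $G_{>j}$. Gaussian integration gives
\begin{equation}\label{gauss}
\Big(\EE\,e^{\frac{\theta_1}2\|\xi+\zeta\|^2_{\Gamma_j,Y}}\Big)^{1/\theta_1}
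=\det\big(1-\theta_1\Gamma_j^{-1}\tilde G\big)^{-1/2\theta_1}\,
e^{\frac12\|\xi\|^2_{\Gamma_j-\theta_1\tilde G,Y}},
\end{equation}
where both operators in the determinant are compressed to $L^2(Y^+)$. By \eqref{gamma} the eigenvalues of $\theta_1\Gamma_j^{-1}\tilde G$ are at most $1-c$. By Lemma \ref{frd} their sum is at most $C|Y|$. So the determinant factor is at most $C^{|Y|}$. H\"older's inequality and \eqref{moment} now yield
$$
\EE\,w_j^Y(\xi+\zeta)\le C^{|Y|}\exp\Big(\tfrac12\|\xi\|^2_{\Gamma_j-\theta_1\tilde G,Y}+2t_1\sum_{B\subset Y}[\xi]^2_{j,B}\Big).
$$
This implies 3). For 4), use \eqref{gamma} and the monotonicity of the quadratic form. Each $B'^+$ contains at most $16\kappa$ of the sets $B^+$, so by \eqref{scale} the last sum is at most $16L^{-2}\sum_{B'\subset Y'}[\xi]^2_{j+1,B'}$.
\end{proof}

\section{The renormalization map}

For a $j$-polymer $Y$ we consider holomorphic functions $K$ of a complex field in $C^3(Y^+)$, with the norm
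$$
\|K\|_{j,Y}=\sup|K(\xi+\xi')|\,/\,w_j^Y(\xi).
$$
The supremum is over real $\xi$ and complex $\xi'$ with $\max_{B\subset Y}|\xi'|_{j,B}<1$, and $K$ is defined on the set of these sums.

An {\it activity} assigns such a function $K(Y)$ to each nonempty connected $j$-polymer. We require that $K(Y)$ depend only on the values of the field on the lattice lines, that it be real on real fields, and that $K$ be covariant under translations by blocks. For a general polymer, $K(Y)$ is the product over its components, and $K(\emptyset)=1$. Put $\epsilon_j=\epsilon L^{-3j/4}$. Let $\mathcal K_j$ be the Banach space of activities with the norm
$$
\|K\|_j=\sup_{Y\ \rm connected}\epsilon_j^{-(1+|Y|)/2}\|K(Y)\|_{j,Y}.
$$
It does not depend on $z$.

To each connected $j$-polymer $Z$ we attach a connected $(j+1)$-polymer $\pi(Z)$. If $|Z|>L/8$, it is the union of the $(j+1)$-blocks meeting $Z$. If $|Z|\le L/8$, it is a single block, chosen as follows. In each direction in which there are at least two $(j+1)$-blocks, $Z$ projects onto a short interval, and we select the block according to the left end of this interval. In both cases every block $B$ of $Z$ has $B^+\subset B'^+$ for some block $B'$ of $\pi(Z)$. Moreover,
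\begin{equation}\label{shrink}
|\pi(Z)|\le(1+|Z|)/2 .
\end{equation}
To see this for $|Z|>L/8$, visit all blocks of $Z$ by a walk of length at most $2|Z|$ and cut the walk into pieces of length $L$. There are at most $10|Z|/L$ pieces, and each meets at most $16$ large blocks. So \eqref{shrink} holds when $L\ge320$. For a general polymer, $\pi(Y)$ is the union of the $\pi(Z)$ over its components.

The {\it renormalization map} sends $K\in\mathcal K_j$ to
\begin{equation}\label{rg}
K'(Y',\xi)=\sum_{\pi(Y)=Y'}\EE_{j+1}K(Y,\xi+\zeta).
\end{equation}
This expression is multiplicative over the components of $Y'$. Indeed, if $Y_1'$ and $Y_2'$ do not touch, the polymers with $\pi(Y)=Y_1'\cup Y_2'$ are exactly the unions $Y_1\cup Y_2$ with $\pi(Y_i)=Y_i'$. The sets $Y_i^+$ lie in $Y_i'^+$, so the values of $\zeta$ on their lattice lines are independent. Thus $K'$ is an activity, and in finite volume
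\begin{equation}\label{sum}
\sum_{Y'}K'(Y',\xi)=\EE_{j+1}\sum_YK(Y,\xi+\zeta).
\end{equation}
Write $K'=\mathcal L_jK+\mathcal N_jK$, where $\mathcal L_jK$ collects the terms of \eqref{rg} in which $Y$ is a single block.

We need to differentiate in $z$. Gaussian integration by parts shows that the derivative of $\EE_{\tilde G}K$ in a direction $\dot G$ is $\frac12\EE_{\tilde G}\Delta_{\dot G}K$, where $\Delta_{\dot G}$ is the contraction of the second derivative $D^2$ with $\dot G$. If $\|\dot G\|\le\gamma_{j+1}$, then
$$
\Delta_{\dot G}K=\EE_{\gamma_{j+1}+\dot G}\,D^2K(\zeta,\zeta)-\EE_{\gamma_{j+1}}D^2K(\zeta,\zeta).
$$
Lemma \ref{weights} also holds for convex combinations of the covariances $G_{j+1}(z)$. Cauchy's inequality in $\xi'$, \eqref{moment} and Lemma \ref{frd} therefore give the following rule.

\smallskip
(D) {\it On the smaller set $\max_B|\xi'|_{j,B}<\frac12$, the function $\EE_{j+1}K(Y)$ is smooth in $z$. Its derivatives of order $r$ are bounded by $C_L|Y|^r\|K(Y)\|_{j,Y}$ times the bounds in parts $3)$ and $4)$ of Lemma \ref{weights}.}
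\smallskip

\noindent By \eqref{scale}, the fields $\xi'$ allowed at scale $j+1$ lie in this smaller set.

\begin{lemma}\label{nonlinear}
Fix a radius, and let $\epsilon$ be sufficiently small in terms of it and of $L$. On the ball of this radius, $\mathcal N_j:\mathcal K_j\to\mathcal K_{j+1}$ is smooth in $(K,z)$. The map and each of its derivatives are bounded by $C_L\epsilon^{1/12}$.
\end{lemma}

\begin{proof}
Let $Y$ have $r$ components, and put $t=r+|Y|$. In the terms of $\mathcal N_j$ we have $t\ge3$. By Lemma \ref{weights}, such a term has $\|\cdot\|_{j+1,Y'}$-norm at most $C^{|Y|}\epsilon_j^{t/2}$. By \eqref{shrink}, $|Y'|\le t/2$, and so
$$
\frac t2-\frac{1+|Y'|}2\ge\frac t4-\frac12\ge\frac t{12}\ge\frac{|Y|}{12}.
$$
After division by $\epsilon_{j+1}^{(1+|Y'|)/2}$, the term is at most $(C_L\epsilon^{1/12})^{|Y|}$. We have $|Y|\ge|Y'|$, and at most $2^{16L^4|Y'|}$ polymers satisfy $\pi(Y)=Y'$. This gives the bound on $\mathcal N_j$.

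The same estimate holds for complex activities, so Cauchy's inequality on a larger ball bounds the derivatives in $K$. For derivatives in $z$ use (D), and bound the power of $|Y|$ by a constant times $2^{|Y|}$.
\end{proof}

We regard $H\in\mathcal H$ as an activity which equals $\int_BH(\xi)$ on a block $B$ and vanishes on larger connected polymers. Put
$$
|H|_j=\epsilon_j^{-1}\max\big(n_j|\lambda|,\ n_j^{1/2}\ell_j^{-|\alpha|}|\mu_\alpha|,\ |q|\big).
$$
Then $\|H\|_j\le C|H|_j$ by Lemma \ref{weights}. We have $\mathcal L_jH=\mathcal A_jH$, where $\mathcal A_j:\mathcal H\to\mathcal H$ adds $\frac12\EE_{j+1}(\zeta\cdot q\zeta)$ to $\lambda$ and leaves $\mu,q$ unchanged. Here the covariance is held fixed, so that $\mathcal A_j$ is linear. We use the same definition for $j=-1$. For $j\ge0$ the added constant is at most $C|q|/n_j$, and $\kappa^{-1/2}L^{|\alpha|}\le L^{1/2}$. Consequently,
\begin{equation}\label{A}
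|\mathcal A_j^{-1}H|_j\le C|H|_j\le CL^{-1/4}|H|_{j+1}.
\end{equation}
The next lemma says that $\mathcal L_j$ contracts in the remaining directions.

\begin{lemma}\label{linear}
There is a linear map $\mathcal P_j:\mathcal K_j\to\mathcal H$ such that, with $\mathcal M_jR=\mathcal L_jR-\mathcal P_jR$,
$$
|\mathcal P_jR|_j\le C\|R\|_j,\qquad\|\mathcal M_jR\|_{j+1}\le CL^{-1/4}\|R\|_j .
$$
Both maps are smooth in $z$, with derivatives bounded by $C_L$ in these norms.
\end{lemma}

\begin{proof}
Let $\|R\|_j=1$, fix a block $B$, and put $\tilde R=\EE_{j+1}R(B)$. By Lemma \ref{weights},
\begin{equation}\label{Rt}
|\tilde R(\xi)|\le C\epsilon_j\exp\big(C|\xi|^2_{j,B}\big)\qquad\text{if }|{\rm Im}\,\xi|_{j,B}<\tfrac12 .
\end{equation}
By a test polynomial we mean a polynomial of degree at most two on $B^+$. If $\beta\ge2\ell_j$, then $B^+$ is a box and we allow all four variables. If $\beta\le\ell_j$, we allow only the space variables.

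Define $H=\mathcal P_jR$ by three conditions on $D_B=\tilde R-H(B)$. Its value at $0$ vanishes. Its first derivative at $0$ vanishes on test polynomials. Its second derivative at $0$ vanishes on constant fields. If $\beta\le\ell_j$, we set the coefficients of the time differences equal to zero.

These conditions determine $H$. Testing with the monomials $n_j^{-1/2}((x-x_B)/\ell_j)^\alpha$, where $x_B$ is the corner of $B$, gives a triangular system for the vectors $n_j^{1/2}\ell_j^{-|\alpha|}\mu_\alpha$, with bounded entries and diagonal $\alpha!$. Hence $|H|_j\le C$, by \eqref{Rt} and Cauchy's inequality. By translation covariance, $H$ does not depend on $B$. The function $D_B$ again satisfies \eqref{Rt}, and
$$
(\mathcal M_jR)(B')=\sum_{B\subset B'}D_B .
$$

Let $\xi$ be real and $|\xi'|_{j+1,B'}<1$. Put $\tilde\xi=\xi+\xi'$ and $t=1+|\xi|_{j+1,B'}$, so that $|\tilde\xi|_{j,B}\le\kappa^{-1/2}t$. There are a constant $\xi_0$ and a test polynomial $\xi_2$ such that
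$$
|\tilde\xi-\xi_0|_{j,B}\le CL^{-1}\kappa^{-1/2}t,\qquad|\tilde\xi-\xi_2|_{j,B}\le CL^{-3}\kappa^{-1/2}t .
$$
For $\beta\ge2\ell_j$ this is Taylor's formula. For $\beta\le\ell_j$, apply that formula to the time average of $\tilde\xi$. The difference between $\tilde\xi$ and its average has mean zero in time. Its derivatives of order $r\le3$ are therefore at most $C\beta^{3-r}$ times the supremum of the third derivatives of $\tilde\xi$, which gives the same bounds.

Expand $D_B$ at $0$ to second order. The remainder is at most $C\epsilon_j|\tilde\xi|^3_{j,B}\exp(C|\tilde\xi|^2_{j,B})$. This follows from Cauchy's inequality if $|\tilde\xi|_{j,B}\le\frac14$, and directly from \eqref{Rt} otherwise. Using the three conditions, we get
$$
|D_B(\tilde\xi)|\le C\epsilon_j\big(L^{-3}\kappa^{-1/2}t+L^{-1}\kappa^{-1}t^2+\kappa^{-3/2}t^3\big)e^{Ct^2/\kappa}.
$$
Sum over the $\kappa$ blocks in $B'$. Since $L^3\le\kappa\le L^4$, the sum is at most $C\epsilon_jL^{-1}t^3e^{Ct^2/\kappa}$. For large $L$ this is at most $C\epsilon_jL^{-1}w_{j+1}^{B'}(\xi)$, by Lemma \ref{weights}. Now use $\epsilon_j=L^{3/4}\epsilon_{j+1}$.

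The argument used only \eqref{Rt} and is linear in $\tilde R$. By (D), it applies to the derivatives of $\tilde R$ in $z$ as well.
\end{proof}

\section{Choice of the harmonic crystal}

With $\mathcal U$ as in \eqref{calU}, define for $0$-blocks $B$ and $0$-polymers $Y$
$$
I(B,\xi)=e^{-\int_B\mathcal U(\xi)}-1,\qquad
K_0(Y,\xi)=\EE_0\prod_{B\subset Y}I(B,\xi+\zeta).
$$
Then $K_0$ is multiplicative over components. In finite volume,
\begin{equation}\label{start}
\sum_YK_0(Y,\xi)=\EE_0\exp\Big(-\int\mathcal U(\xi+\zeta)\Big).
\end{equation}
For the moment we keep the parameter $z$ of the covariance independent of $H$. We write $K_0=\mathcal A_{-1}H+\mathcal N_{-1}H$.

\begin{lemma}\label{initial}
Let $|H|_0$ be bounded by a fixed constant, let $\epsilon$ be small, and suppose $\hslash\le\epsilon^4$ and $|y|\le\epsilon^2$. Then $\mathcal N_{-1}H\in\mathcal K_0$ is smooth in $(H,z,y)$, and each derivative is bounded uniformly in $\beta$ and $N$. The map and its first derivatives in $H$ and in the matrix $q$ of the covariance are bounded by $C_L\epsilon^{1/2}$.
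\end{lemma}

\begin{proof}
By (W1) and Taylor's formula, for $|{\rm Im}\,\xi|\le2$,
$$
|W_g(\xi)-\tfrac12\xi\cdot\xi|\le C\sqrt g\,(1+|\xi|)^{\nu+3}.
$$
For real $\xi$ and real $s$ with $|s|\le2$, the first order term in the expansion of $W_g(\xi+is)$ is imaginary. Thus, by (W1) and (W2), for small $g$,
$$
{\rm Re}\,W_g(\xi+is)\ge W_g(\xi)-C\big(1+g^{\nu/2}|\xi|^\nu\big)\ge c_1|\xi|^2-C .
$$

Let $\xi$ be a real continuous field, and let $\|\xi\|_B$ be its supremum on the lattice lines in $B^+$. Let $\xi'$ be complex with $\sup|\xi'|\le1$, and allow $H$ to be complex too. The number $x=-\int_B\mathcal U(\xi+\xi')$ satisfies
\begin{gather*}
{\rm Re}\,x\le\frac1{2\theta_3}\int_B|\xi|^2+C\epsilon\|\xi\|_B^2+C,\\
|x-H(B,\xi+\xi')|\le C\epsilon^2(1+\|\xi\|_B)^{\nu+3}.
\end{gather*}
Recall that $|e^x-1-x|\le|x|^2\max(1,e^{{\rm Re}\,x})$. For any fixed $\delta_1>0$ and small $\epsilon$ we obtain, at the field $\xi+\xi'$,
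\begin{equation}\label{I}
|I(B)|\le C\epsilon\,\tilde w_B(\xi),\qquad|I(B)-H(B)|\le C\epsilon^2\tilde w_B(\xi),
\end{equation}
where
$$
\tilde w_B(\xi)=\exp\Big(\frac1{2\theta_3}\int_B|\xi|^2+\delta_1\|\xi\|_B^2\Big).
$$

We claim that $\delta_1$ can be fixed so that
\begin{equation}\label{w0}
\EE_0\prod_{B\subset Y}\tilde w_B(\xi+\zeta)\le C^{|Y|}w_0^Y(\xi).
\end{equation}
Apply H\"older's inequality with exponent $\theta_1$. We have $\theta_3-\theta_1G_0\ge\Gamma_0+(\theta_3-\theta_2)$. So, as in \eqref{gauss}, the terms with integrals contribute at most
$$
C^{|Y|}\exp\Big(\tfrac12\|\xi\|^2_{\Gamma_0,Y}-c\int_Y|\xi|^2\Big).
$$
In the other terms use $\|\xi+\zeta\|_B^2\le2\|\xi\|_B^2+2\|\zeta\|_B^2$. For small $\delta_1$, the first part is absorbed by means of \eqref{poinc}. For the second, note that $G_0\le C(1+\omega^2)^{-1}$, so that $\|\zeta\|_B$ has a uniform Gaussian tail by Fernique's theorem. The blocks fall into $16$ classes, within each of which the $\|\zeta\|_B$ are independent. One more use of H\"older's inequality proves \eqref{w0}.

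It follows that $\|K_0(Y)\|_{0,Y}\le(C\epsilon)^{|Y|}$ and $\|K_0(B)-(\mathcal A_{-1}H)(B)\|_{0,B}\le C\epsilon^2$. Hence $\|\mathcal N_{-1}H\|_0\le C\epsilon^{1/2}$. Derivatives in $H$ are bounded by Cauchy's inequality. Derivatives of the covariance are treated as in (D), with $\gamma_0$ and the norms $\|\cdot\|_B$. There is room for this, since $|\xi'|_{0,B}<1$ implies $\sup|\xi'|<\frac12$. Finally, derivatives of $W_g$ in $y$ and in $g=\hslash/\tau$ grow polynomially in $\xi$. They are absorbed by $\tilde w_B$, at the cost of a power of $|Y|$ and a constant depending on $\hslash$.
\end{proof}

From now on the covariance and $H$ have the same $q$. We define $K_1,K_2,\dots$ from $K_0$ by \eqref{rg}.

\begin{proposition}\label{tune}
Let $L$ be large, let $\epsilon$ be small in terms of $L$, and let $\hslash\le\epsilon^4$. Take $N=\infty$ and $\beta\le\infty$. For $\tau$ near $\tau_0$ and $|y|<\epsilon^2$ there is $H=H^\beta(\tau,y)\in\mathcal H$, with $|q|\le\epsilon$ and $|H|_0\le C$, such that
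$$
\sup_j\|K_j\|_j\le C .
$$
It is smooth in $(\tau,y)$, and each derivative is bounded uniformly in $\beta$.
\end{proposition}

\begin{proof}
We look for $K_j=H_j+R_j$. Give the sequences $(H_j,R_j)_{j\ge0}$ the norm $\sup_j\max(|H_j|_j,b\|R_j\|_j)$, where $b\ge1$. On the unit ball consider the map
\begin{align*}
H_j^{\rm new}&=\mathcal A_j^{-1}(H_{j+1}-\mathcal P_jR_j),\\
R_{j+1}^{\rm new}&=\mathcal M_jR_j+\mathcal N_j(H_j+R_j),\\
R_0^{\rm new}&=\mathcal N_{-1}(\mathcal A_{-1}^{-1}H_0).
\end{align*}
All operators are taken at $z=(q,\tau)$, where $q$ is the quadratic coefficient of $H_0$.

For fixed $z$, the linear part has norm at most $C(L^{-1/4}+b^{-1})$, by \eqref{A} and Lemma \ref{linear}. Choose $b$ and $L$ so that this is at most $\frac14$. By Lemmas \ref{nonlinear} and \ref{initial}, the remaining terms and their first derivatives are at most $C_L\epsilon^{1/12}$. The dependence of $z$ on $H_0$ adds at most $C_L\epsilon$ to the derivative, since $|q|\le\epsilon|H_0|_0$. For small $\epsilon$, the map therefore sends the unit ball into the ball of radius $\frac12$, with Lipschitz constant at most $\frac12$.

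All its derivatives are bounded uniformly in $j$ and $\beta$. By the implicit function theorem, its fixed point is smooth in $(\tau,y)$ with uniform bounds. Put $H=\mathcal A_{-1}^{-1}H_0$. At the fixed point, $K_0=H_0+R_0$ and
$$
H_{j+1}+R_{j+1}=(\mathcal L_j+\mathcal N_j)(H_j+R_j).
$$
Thus $K_j=H_j+R_j$ for all $j$.
\end{proof}

\section{Computation of the free energy}\label{s:free}

Now $L$, $\epsilon$ and $\hslash$ are fixed, and constants may depend on them. We use two known results.

The first is the Gaussian correlation inequality \cite{Royen}. For a centered Gaussian measure, the measure of an intersection of closed symmetric convex sets is at least the product of their measures.

The second is the convergence of the cluster expansion \cite{KP}, in the following form. Suppose that real numbers $K(Y)$ are multiplicative over components, and that $|K(Y)|\le t^{|Y|}$ with $t$ below an absolute constant. Then $\sum_YK(Y)>0$, and the absolute value of its logarithm is at most $Ct$ times the number of blocks.

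\begin{proposition}\label{last}
There is $\eta_0>0$ with the following property. Let $\beta$ and $N\ge4\ell_j$ be finite. Take either $H=H^\beta$, or $H=H^\infty$ with $\beta\ge4\ell_j$. Then for every constant field with $|\bar\xi|\le n_j^{-1/2}$,
$$
\frac1{\beta N^3}\Big|\log\EE_G\exp\Big(-\int\mathcal U(\bar\xi+\zeta)\Big)\Big|\le C\,n_j^{-1}\ell_j^{-\eta_0}.
$$
\end{proposition}

\begin{proof}
Define $K_0,\dots,K_j$ on the torus, starting from $H$. We first check that their norms are bounded. For an $i$-block $B$ with $i\le j$, the function $K_i(B)$ is built from polymers of earlier scales lying in $B^+$, and from the covariances $G_0,\dots,G_i$ restricted to $B^+$. These data and the weight $w_i^B$ are unaffected by a period of length at least $4\ell_i$. So $K_i(B)$ is the same as in Proposition \ref{tune} and obeys the same bound. On larger connected polymers, $K_i$ is given by $\mathcal N_{i-1}$ alone. Lemmas \ref{initial} and \ref{nonlinear} then give $\|K_i\|_i\le C$ by induction, with a constant independent of $\epsilon$.

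Let $n=\beta N^3/n_j$ be the number of $j$-blocks, and put $\mathcal Z=\sum_YK_j(Y)$. By \eqref{start} and \eqref{sum}, $\mathcal Z$ is positive on real fields, and the expectation to be estimated equals $\EE_{>j}\mathcal Z(\bar\xi+\zeta)$. By Lemma \ref{weights},
$$
\EE_{>j}\mathcal Z(\bar\xi+\zeta)\le\sum_Y(C\epsilon_j^{1/2})^{|Y|}\le\exp\big(C\epsilon_j^{1/2}n\big).
$$

For the lower bound, restrict to the event that $|\zeta|_{j,B}^2\le c_2\log(1/\epsilon_j)$ for all blocks $B$. If $c_2$ is small, part 2) of Lemma \ref{weights} gives $|K_j(Y,\bar\xi+\zeta)|\le\epsilon_j^{|Y|/4}$ on this event. Hence $\mathcal Z\ge\exp(-C\epsilon_j^{1/4}n)$ there. By \eqref{moment}, the condition fails in a given block with probability at most $C\epsilon_j^{t_0c_2}$. By the correlation inequality, the event has probability at least $(1-C\epsilon_j^{t_0c_2})^n$. The constants in these estimates are independent of $\epsilon$, which we take small enough for them to apply.

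Thus the logarithm is at most $C\epsilon_j^cn$ in absolute value. Since $\epsilon_j$ is a constant times $\ell_j^{-3/4}$, the proposition follows.
\end{proof}

We may suppose $\eta_0\le1$. Write $\lambda^\beta$ and $q^\beta$ for the coefficients of $H^\beta$. We draw three conclusions from \eqref{FK} and Proposition \ref{last}.

\medskip
\noindent{\bf (1) Smoothness.} Take $H=H^\beta$ and $\bar\xi=0$. Letting $N\to\infty$ and then $j\to\infty$, we get
\begin{equation}\label{exact}
\phi_\beta(\tau,y):=\lim_N\phi_{\beta,N}(\tau,y)=\lambda^\beta+\phi^0_\beta(q^\beta,\tau).
\end{equation}
Next take $H=H^\infty$, and let $\beta$, $N$ and $j$ tend to infinity in this order. This shows that the ground state energy per cell has a limit $\phi_\infty$, given by \eqref{exact} with $\beta=\infty$.

The derivative of \eqref{harm} in $z$ is
$$
\frac1{2\beta}\sum_{\omega\in2\pi\Z/\beta}\int\tr\big((\omega^2+a)^{-1}\partial a\big)\frac{dk}{(2\pi)^3},
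$$
where the sum becomes an integral if $\beta=\infty$. Every $z$-derivative $a'$ of $a$ satisfies $-Ca\le a'\le Ca$. So the integrand and all its $z$-derivatives are $O((1+\omega^2)^{-1})$. Together with Proposition \ref{tune}, this shows that {\it each derivative of $\phi_\beta$ in $(\tau,y)$ is bounded uniformly in $\beta\le\infty$}.

\medskip
\noindent{\bf (2) The elastic constants.} Fix $(\tau,y)$ and put $q=q^\infty(\tau,y)$. For $y'\in\R^M$, let $Q(y')$ be the minimum of $\xi\cdot(1+q)\xi$ over $y'+{\rm range}\,P$. The minimizer $\bar\xi$ is linear in $y'$ and satisfies $P(1+q)\bar\xi=0$.

For small $y'$ with $\bar\xi\neq0$, take $H=H^\infty(\tau,y)$ and the largest $j$ with $|\bar\xi|\le\ell_j^{-2}$. Letting $\beta\to\infty$ and then $N\to\infty$, we obtain
$$
\phi_\infty(\tau,y+y')=\phi_\infty(\tau,y)+(1-P)\mu_0\cdot y'+\tfrac12Q(y')+O\big(|y'|^{2+\eta_0/2}\big).
$$
This is trivially true if $\bar\xi=0$. Since $U_0(F)=g\,\phi_\infty(\tau,g^{-1/2}\xi_F)$, the matrix defined by \eqref{acoustic} satisfies
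\begin{equation}\label{AQ}
\mathbf b\cdot A_\chi\mathbf b=\frac{4\pi^2}{m(V_0)}\,Q(\xi_{\mathbf b\otimes\chi}).
\end{equation}

\medskip
\noindent{\bf (3) The thermal part.} Take $H=H^\infty$, $\bar\xi=0$, and the largest $j$ with $4\ell_j\le\beta$. Letting $N\to\infty$ and subtracting \eqref{exact} for $\beta=\infty$, we find
\begin{equation}\label{thermal}
\phi_\beta-\phi_\infty=\phi^0_\beta(q^\infty,\tau)-\phi^0_\infty(q^\infty,\tau)+O\big(\beta^{-4-\eta_0}\big),
\end{equation}
uniformly in $(\tau,y)$. To this accuracy, the thermal free energy of the interacting crystal is that of a harmonic crystal which does not depend on $\beta$.

\section{Derivation of the $T^3$-law}

It remains to evaluate \eqref{thermal} and to differentiate it. We need the acoustic branches of $a=J^*(1+q^\infty)J$. They are found by second order perturbation theory, as in \cite{SS}, except that the atoms in a cell may now relax relative to one another (compare \cite{BH}).

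The eigenvalues of $a$ at the wave vector $2\pi\chi$ are those of the form $\tau^2\,du\cdot(1+q^\infty)\overline{du}$ relative to $\sum_{V_0}m|u|^2$. Write a Bloch function as
$$
u(x)=e^{2\pi i\chi\cdot\varPhi(x)}\big(\mathbf b+u_1(x)\big),
$$
where $u_1$ is periodic and $\sum_{V_0}mu_1=0$. In the cell $\sigma=0$,
$$
du=2\pi i\,\xi_{\mathbf b\otimes\chi}+du_1+O\big(|\chi|^2|\mathbf b|+|\chi||u_1|\big).
$$
The map $u_1\mapsto du_1$ is a bijection onto the complexified range of $P$. Eliminating $u_1$ by a Schur complement therefore produces the minimum that defines $Q$. By \eqref{AQ}, the three lowest eigenvalues are $\tau^2s_i(\chi)^2+O(|\chi|^3)$, where $s_i(\chi)^2$ are the eigenvalues of $A_\chi$. The other eigenvalues are bounded away from zero. The bound $a(k)\ge c|k|^2$ shows that $A_\chi\ge c|\chi|^2$.

The acoustic frequencies are thus $\tau s_i(\chi)+O(|\chi|^2)$. Inserting them into \eqref{harm} and using polar coordinates, we get
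\begin{align*}
\phi^0_\beta-\phi^0_\infty
&=\frac{\mathbf V}\beta\sum_{i=1}^3\int_{\R^3}\log\big(1-e^{-\beta\tau s_i(\chi)}\big)\,d\chi+O(\beta^{-5})\\
&=\frac{3c_0}{\tau^3\beta^4}\int_0^\infty x^2\log(1-e^{-x})\,dx+O(\beta^{-5}).
\end{align*}
The last integral equals $-\pi^4/45$. Multiply \eqref{thermal} by $g=\hslash/\tau$ and recall that $T=\hslash/\tau\beta$. We conclude that
$$
r_\beta(\tau,F):=f(T,F)-U_0(F)+\frac{\pi^4}{15}c_0(F)\hslash^{-3}T^4=O\big(\beta^{-4-\eta_0}\big),
$$
uniformly for $\tau$ near $\tau_0$ and $F$ near $0$.

By conclusion (1) of Section \ref{s:free}, the functions $U_0$ and $c_0$ are smooth, and $r_\beta$ is bounded in every $C^n$ norm uniformly in $\beta$. On a fixed box we have the interpolation inequality
$$
\|r_\beta\|_{C^l}\le C_n\|r_\beta\|_{C^0}^{1-l/n}\|r_\beta\|_{C^n}^{l/n}.
$$
Taking $n$ large, we see that every derivative of $r_\beta$ is $O(\beta^{-4-\eta_0/2})$. At fixed $\beta$ we have $T\partial_T=-\tau\partial_\tau$. All constants are uniform in $\tau_0$, and finitely many neighborhoods of points $\tau_0$ cover $[1,2]$. So all temperatures below $\hslash/4\ell_0$ are covered. We have proved our main result.

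\begin{theorem}\label{main}
Let $X$ be a crystal lattice in $\R^3$, and let $W$ satisfy {\rm (W1)} and either {\rm (W2)} or {\rm (W2$'$)}. There is $\hslash_0>0$ such that, for each fixed $\hslash\in(0,\hslash_0)$, there are $T_0,\eta>0$ and a neighborhood $\mathcal O$ of $F=0$ with the following properties.

$1)$ The limits \eqref{limits} exist and are $C^\infty$ for $0<T<T_0$ and $F\in\mathcal O$.

$2)$ The matrix $A_\chi$ defined from $U_0$ by \eqref{acoustic} is positive definite for $\chi\ne0$.

$3)$ Let $c_0(F)=\frac{\mathbf V}3\int_{S^2}\tr A_\Omega^{-3/2}\,d\Omega$. For all $r\ge0$ and all multi-indices $\alpha$,
$$
(T\partial_T)^r\partial_F^\alpha\Big(f(T,F)-U_0(F)+\frac{\pi^4}{15}c_0(F)\hslash^{-3}T^4\Big)=O(T^{4+\eta})
$$
as $T\downarrow0$, uniformly on $\mathcal O$. In particular, the internal energy and the specific heat satisfy
\begin{align*}
U(T)-U_0&=\frac15\pi^4c_0\hslash^{-3}T^4+O(T^{4+\eta}),\\
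C(T)&=\frac45\pi^4c_0\hslash^{-3}T^3+O(T^{3+\eta}).
\end{align*}
\end{theorem}

\section{Final remarks}

The harmonic theory is recovered for very heavy atoms. We may take $\epsilon=\hslash^{1/4}$ in the construction, so that $q^\infty\to0$ as $\hslash\to0$. By \eqref{AQ}, $c_0(0)$ then tends to the constant of the harmonic approximation. For the quadratic potentials of \cite{SS}, it equals their constant for every $\hslash$.

One derivative in $F$ gives the thermal stress:
$$
\partial_Ff(T,F)-\partial_FU_0(F)=-\frac13\big(\partial_F\log c_0\big)\big(U(T)-U_0\big)+O(T^{4+\eta}).
$$
This is Gr\"uneisen's relation at low temperature, with the Gr\"uneisen tensor expressed through the third derivatives of the exact ground state energy. Also, the proof gives $T_0=\hslash/4\ell_0$ with $\ell_0$ independent of $\hslash$. So the free energy has no singularity below a fixed fraction of the Debye temperature.

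As in \cite{SS}, the atoms are labelled by the vertices of a fixed graph, and their bonds do not break. The theorem therefore does not address the formation of a crystal from free particles, or the effects of vacancies and exchange. Nor does it cover light atoms, for which a non-convex potential may favor a different ground state.

\end{document}
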